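\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{assK}{Assumption (K)}
\newtheorem*{assE}{Assumption (E)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\rank}{rank}

\title{Maurey's extension problem and multiple data discrepancies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maurey proved in 1974 that every bounded operator from a subspace of a Banach space of type 2 into a space of cotype 2 extends to the whole space. We show that this extension property characterizes type 2. The main tool is a stability estimate for a coupled regularization functional in which every data channel has its own weight. We also show that Hilbert space targets do not suffice: there is a space in which all Hilbert-space-valued operators extend, but which is not of type 2 and in which some $\ell_1$-valued operator does not extend.

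As a complement, we prove that linear estimators are minimax up to a constant in all Gaussian linear inverse problems over the unit ball, with Euclidean loss, if and only if the space has type 2. This confirms conjectures of Neykov and of Javanmard and Zhang.
\end{abstract}

\section{Introduction}

Whether a bounded operator can be extended from a subspace is a basic question in Banach space theory. It is also a question about inverse problems. If the subspace is the kernel of a measurement operator with finite rank, extensions correspond to linear reconstruction methods, and their norms to worst-case errors.

The central positive result is due to Maurey \cite{Mau}. If $X$ has type 2, then it has the \emph{Maurey extension property}:
\begin{itemize}
\item[$(M_c)$] Every bounded operator from a subspace of $X$ into a Banach space $Y$ of cotype 2 extends to a bounded operator from $X$ to $Y$.
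\end{itemize}
Two particular targets have received special attention. We write $(M_1)$ and $(M_2)$ for the same property with $Y=\ell_1$ and with $Y$ a Hilbert space, respectively. The following questions arise.
\begin{itemize}
\item Does $(M_c)$ imply type 2?
\item Does $(M_2)$ already imply $(M_c)$, or at least $(M_1)$?
\item For which spaces are linear methods optimal, up to a constant, if the measurements are corrupted by Gaussian noise?
\end{itemize}
The first question is Maurey's extension problem. It is discussed, together with the second one, by Casazza and Nielsen \cite{CN}. We show that the first answer is yes (Theorem \ref{thm:main}) and that the second answer is no, for both parts (Theorem \ref{thm:example}). The spaces in the third question are exactly those of type 2 (Theorem \ref{thm:stat}). We do not decide whether $(M_1)$ implies type 2.

Our approach comes from the work of Holler, Huber and Knoll \cite{HHK} on functionals of the form
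\begin{equation}\label{eq:tik}
R(x)+\sum_{k}\lambda_k D_k(T_kx,f_k).
\end{equation}
There, the data is split into channels that interact only through the regularizer $R$. Each channel gets its own parameter $\lambda_k$, adapted to its noise level, and channels with exact data become hard constraints. We use this idea, though none of their theorems. A family of vectors witnessing the failure of type 2 may be spread over many scales, each of which is harmless on its own. We treat each scale as a channel, let $R$ be a multiple of the norm of $X$, and choose the weights such that all channels fluctuate equally. This controls the sum over all scales, with a constant independent of their number.

To the best of our knowledge, the strongest earlier results on the first two questions are the following. Milman and Pisier \cite{MP} showed that $(M_2)$ implies weak type 2. Casazza and Nielsen \cite{CN} showed that, under $(M_c)$, every operator from $\ell_\infty$ to $X^*$ is 2-summing. They deduced type 2 under the additional hypothesis of the Gaussian average property, which covers Banach lattices and, more generally, spaces with the Gordon--Lewis property. Theorem \ref{thm:main} needs no such hypothesis.

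Regarding the third question, near-optimality of linear methods is known for quadratically convex orthosymmetric sets in the sequence model \cite{DLM} and, up to logarithmic factors, for ellitopes and spectratopes under indirect observations \cite{JN1,JN2}. For direct observations, Neykov \cite[Section 2]{Ney2} conjectured that projection estimators are minimax up to a polynomial in the type 2 constant. Corollary \ref{cor:ney} proves this.

\subsection{Outline of the paper}
Section 2 contains the stability estimate and its main consequence. In Section 3 we specialize to targets of cotype 2 and solve the extension problem. In Section 4 we construct the counterexample for Hilbert space targets. Section 5 deals with noisy data.

\section{General stability results}

\subsection{Notation and problem setting}
All spaces are real and all operators are linear and bounded. We write $|\cdot|$ for Euclidean norms, $|\cdot|_1$ for the $\ell_1$ norm, $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm and $B_X$ for the closed unit ball of $X$. The letter $g$ denotes a standard Gaussian vector. For $u\colon\R^N\to X$ we put $\ell(u)=(\EE\|ug\|^2)^{1/2}$.

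We call $u$ \emph{normalized} if $\sum_i\|ue_i\|^2\le1$. The Gaussian type 2 constant $T_2(X)$ is the supremum of $\ell(u)$ over all normalized $u$. It is finite exactly if $X$ has type 2, and it is at most the Rademacher type 2 constant. The norm of factorization through a Hilbert space $H$ is
\[
\gamma_2(S)=\inf\{\|V\|\|U\| : S=VU,\ U\colon X\to H,\ V\colon H\to Y\}.
\]

We use three elementary facts. If $u$ is normalized, then
\begin{equation}\label{eq:hs}
\|u\|\le1\quad\text{and}\quad\|Uu\|_{\HS}\le\|U\|\quad\text{for all }U\colon X\to H.
\end{equation}
If $\Pi_G$ is the orthogonal projection onto a subspace $G\subset\R^N$, then Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\EE\|v\Pi_Gg\|\le\EE\|vg\|\quad\text{for all }v\colon\R^N\to Y.
\end{equation}
Finally, for every finite-dimensional $Z\subset X$ there is a closed subspace $X'$ of finite codimension such that
\begin{equation}\label{eq:mazur}
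\|z\|\le2\|z+x\|\quad\text{and}\quad\|x\|\le3\|z+x\|\qquad(z\in Z,\ x\in X').
\end{equation}
One can take the common kernel of finitely many functionals that norm $Z$ up to a factor 2.

The general results are obtained under the following assumption.

\begin{assK}
There is $K<\infty$ such that for every $u\colon\R^N\to X$ there exists $W\colon X\to\R^N$ with $\ell(W^*)\le K$ and $\operatorname{tr}(Wu)\ge\ell(u)$.
\end{assK}

This is $K$-convexity. By Pisier's theorem \cite{Pis82}, it holds whenever $X$ does not contain the spaces $\ell_1^n$ uniformly; see \cite[Chapters 2 and 3]{Pis89} for the Gaussian formulation. The next lemma is well known.

\begin{lem}\label{lem:K}
Suppose that every operator $B$ from a finite-dimensional subspace of $X$ into a Euclidean space has an extension to $X$ of norm at most $M\|B\|$. Then (K) holds.
\end{lem}
\begin{proof}
Otherwise $X$ contains the spaces $L_1(\{\pm1\}^n)$ uniformly, so these have the same extension property with a constant independent of $n$. Map the $i$th coordinate function to $e_i\in\R^n$. By Khintchine's inequality, this defines an operator of norm at most $\sqrt2$ on their span. Any extension $S$ has the form $Sf=\EE[f\varphi]$ with $|\varphi|\le\|S\|$. Thus $n=\EE\langle\varepsilon,\varphi(\varepsilon)\rangle\le\sqrt n\|S\|$, a contradiction for large $n$.
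\end{proof}

\begin{lem}\label{lem:svd}
Assume (K) and let $u\colon\R^N\to X$. There are an orthonormal basis $(f_i)$ of $\R^N$, functionals $w_i\in X^*$ and numbers $K\|u\|\ge s_1\ge\dots\ge s_N\ge0$ such that
\[
w_i(uf_i)=s_i,\qquad w_i(uf_j)=0\ \ (i\ne j),\qquad \sum_is_i\ge\ell(u),
\]
and $\EE\|\sum_{i\in I}g_iw_i\|\le K$ for every $I\subset\{1,\dots,N\}$.
\end{lem}
\begin{proof}
Take $W$ from (K) and a singular value decomposition $Wuf_i=s_if_i'$, and put $w_i=W^*f_i'$. Then $\sum s_i\ge\operatorname{tr}(Wu)$ and $\|W\|\le\ell(W^*)\le K$. The last assertion follows from rotation invariance and \eqref{eq:jensen}.
\end{proof}

\subsection{Results in the general setting}
The next theorem bounds a sum of channel-wise errors by a functional of the form \eqref{eq:tik}.

\begin{thm}[Coupled stability]\label{thm:stab}
For $k=1,\dots,L$, let $W_k\colon X\to\R^{n_k}$ be operators and $m_k\ge1$ integers. Put $\lambda_k=m_k^{-1/2}$ and $w=\EE\|\sum_kW_k^*g^{(k)}\|$, with independent standard Gaussian vectors $g^{(k)}$. Then there are $m_k\times n_k$ matrices $\Gamma_k$ such that, for all $x\in X$,
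\begin{equation}\label{eq:stab}
\sqrt{2/\pi}\,\sum_k\sqrt{m_k}\,|W_kx|\le2w\|x\|+\sum_k\lambda_k|\Gamma_kW_kx|_1 .
\end{equation}
In particular, $\sum_k\sqrt{m_k}|W_kx|\le3w\|x\|$ under the hard constraints $\Gamma_kW_kx=0$, $k=1,\dots,L$.
\end{thm}
\begin{proof}
Let the rows $\gamma_{kj}$, $1\le j\le m_k$, of the $\Gamma_k$ be independent standard Gaussian vectors, and put
\[
\Phi(x)=\sum_{k,j}\lambda_k|\langle\gamma_{kj},W_kx\rangle|.
\]
The left-hand side of \eqref{eq:stab} equals $\EE\Phi(x)$. The contraction principle \cite[proof of Theorem 4.12]{LT} states that
\[
\EE\sup_{t\in T}\sum_i\varepsilon_i|t_i|\le\EE\sup_{t\in T}\sum_i\varepsilon_it_i
\]
for bounded $T\subset\R^n$ and independent random signs $\varepsilon_i$. Symmetrization followed by contraction gives
\begin{align*}
\EE\sup_{x\in B_X}\big(\EE\Phi(x)-\Phi(x)\big)
&\le2\,\EE\sup_{x\in B_X}\sum_{k,j}\varepsilon_{kj}\lambda_k|\langle\gamma_{kj},W_kx\rangle|\\
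&\le2\,\EE\sup_{x\in B_X}\sum_k\Big\langle\lambda_k\sum_j\varepsilon_{kj}\gamma_{kj},W_kx\Big\rangle=2w.
\end{align*}
The last equality holds because, by the choice of $\lambda_k$, the vectors $\lambda_k\sum_j\varepsilon_{kj}\gamma_{kj}$ are independent and standard Gaussian. Choose a realization for which the supremum on the left is at most $2w$, and use homogeneity.
\end{proof}

\begin{rem}
For $L=1$ this is the low $M^*$ estimate \cite{PT}, with the proof presented in \cite{Ver}. For arbitrary weights, channel $k$ enters the last display with noise level $\lambda_k\sqrt{m_k}$, and our choice makes these levels equal. Applied to one scale at a time, the argument below would only detect $\max_i is_i$, the quantity relevant for weak type 2. The coupled estimate detects $\sum_is_i$.
\end{rem}

As a consequence, the size of a Gaussian vector in $X$ is witnessed by an operator that is defined on a subspace and takes values in $\ell_1(\ell_2)$.

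\begin{prop}\label{prop:witness}
Assume (K) and let $u\colon\R^N\to X$. There are a subspace $G\subset\R^N$ and an operator $B$ from $u(G)$ into a finite $\ell_1$-sum of Euclidean spaces such that
\[
\|B\|\le3K\qquad\text{and}\qquad\EE\|Bu\Pi_Gg\|\ge\tfrac16\big(\ell(u)-3K\|u\|\big).
\]
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:svd} and use coordinates with respect to $(f_i)$. If $N\le3$, then $\ell(u)\le3K\|u\|$ and we take $G=\{0\}$. Otherwise let $L$ be maximal with $2^{L+1}-1\le N$. For $1\le k\le L$ put
\[
I_k=\{2^k,\dots,2^{k+1}-1\},\qquad m_k=2^{k-1},\qquad W_kx=(w_i(x))_{i\in I_k},
\]
and take $\Gamma_k$ from Theorem \ref{thm:stab}. Here $w\le K$ and $W_kuy=(s_iy_i)_{i\in I_k}$.

Let $G_k$ consist of the vectors $y$ supported in $I_k$ with $\Gamma_kW_kuy=0$. Then $\dim G_k\ge m_k$. With $G=\bigoplus_kG_k$, all hard constraints hold on $u(G)$. Hence $Bx=(\sqrt{m_k}W_kx)_k$ has norm at most $3K$ there.

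A standard Gaussian vector in dimension $d$ has expected length at least $\sqrt{2d/\pi}$. Therefore
\[
\EE\|Bu\Pi_Gg\|\ge\sum_{k=1}^L\sqrt{m_k}\,s_{2^{k+1}-1}\,\EE|\Pi_{G_k}g|
\ge\sqrt{2/\pi}\sum_{k=1}^L2^{k-1}s_{2^{k+1}-1}\ge\frac16\sum_{i\ge4}s_i .
\]
In the last step we used that $2^{k+1}s_{2^{k+1}-1}$ dominates the sum of the $s_i$ with $2^{k+1}\le i<2^{k+2}$. Since $s_1+s_2+s_3\le3K\|u\|$, the assertion follows.
\end{proof}

\section{Specification of the target: spaces of cotype 2}

The space $\ell_1(\ell_2)$ embeds into $L_1$ and hence has cotype 2. Its subspaces are the only targets we need. We first pass to a quantitative form of the extension property.

\begin{assE}
The space $X$ is infinite-dimensional, and there is $M\ge1$ with the following property. For all finite-dimensional subspaces $E\subset X$ and $Y\subset\ell_1(\ell_2)$, every $B\colon E\to Y$ has an extension $X\to Y$ of norm at most $M\|B\|$.
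\end{assE}

\begin{lem}\label{lem:uniform}
Let $X$ be infinite-dimensional. Suppose that every operator from a subspace of $X$ into a closed subspace $Y$ of $\ell_1(\ell_2)$ extends to an operator $X\to Y$. Then some closed subspace of $X$ of finite codimension satisfies (E).
\end{lem}
\begin{proof}
Suppose not. Choose inductively closed subspaces $X_1\supset X_2\supset\cdots$ of finite codimension, finite-dimensional spaces $E_n\subset X_n$ and $Y_n\subset\ell_1(\ell_2)$, and operators $B_n\colon E_n\to Y_n$ of norm one such that
\begin{itemize}
\item \eqref{eq:mazur} holds with $Z=E_1+\dots+E_{n-1}$ and $X'=X_n$,
\item $B_n$ has no extension $X_n\to Y_n$ of norm at most $4^n$.
\end{itemize}
A finite sum $x=\sum x_n$ with $x_n\in E_n$ satisfies $\|x_n\|\le4\|x\|$. Thus $x\mapsto(2^{-n}B_nx_n)_n$ is a bounded operator into the $\ell_1$-sum of the $Y_n$, which is a closed subspace of $\ell_1(\ell_2)$. An extension $S$ of it yields extensions of the $B_n$ of norm at most $2^n\|S\|$. This is a contradiction for large $n$.
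\end{proof}

The next statement is a version of the main result of \cite{CN}. We include a proof, which follows the graph argument of Lindenstrauss and Tzafriri \cite{LTz}.

\begin{prop}\label{prop:factor}
Assume (E). If $Z\subset X$ is finite-dimensional and $S\colon Z\to\ell_1(\ell_2)$, then $\gamma_2(S)\le400M^2\|S\|$.
\end{prop}
\begin{proof}
Let $\|S\|=1$ and $\gamma=\gamma_2(S)<\infty$. Write $S=VU$ through a finite-dimensional Hilbert space $H$, with $\|U\|\le1$ and $\|V\|\le2\gamma$. Take $X'$ as in \eqref{eq:mazur}. By Dvoretzky's theorem there is $J\colon H\to X'$ with $|h|\le\|Jh\|\le2|h|$.

Put $\lambda=20M$ and let $Y$ be the space $H$ with the norm $\|Vh\|+\lambda|h|$. It is isometric to a subspace of $\ell_1(\ell_2)$. On $E=\{z+\lambda JUz : z\in Z\}$ define
\[
B(z+\lambda JUz)=Uz\in Y.
\]
By \eqref{eq:mazur}, $\|B\|\le5$. Let $\tilde B\colon X\to Y$ be an extension with $\|\tilde B\|\le5M$. This means that
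\[
\|V\tilde Bx\|+\lambda|\tilde Bx|\le5M\|x\|\qquad(x\in X).
\]
Since $U=\tilde B|_Z+\lambda\tilde BJU$, we have
\[
S=V\circ(\tilde B|_Z)+\lambda\,(V\tilde BJ)\circ U.
\]
Both summands factor through $H$, and we obtain
\[
\gamma\le2\gamma\cdot\frac{5M}{\lambda}+10M\lambda=\frac\gamma2+200M^2.\qedhere
\]
\end{proof}

We can now answer the first question of the introduction.

\begin{thm}[Converse of Maurey's theorem]\label{thm:main}
For a Banach space $X$, the following are equivalent.
\begin{enumerate}
\item $X$ has type 2.
\item $X$ has the Maurey extension property $(M_c)$.
\item Every operator from a subspace of $X$ into a closed subspace $Y$ of $\ell_1(\ell_2)$ extends to an operator $X\to Y$.
\end{enumerate}
\end{thm}
\begin{proof}
That 1 implies 2 is Maurey's theorem \cite{Mau}, and 2 clearly implies 3. Assume 3. We may suppose that $X$ is infinite-dimensional. A space has type 2 as soon as a closed subspace of finite codimension does, so by Lemma \ref{lem:uniform} we may also assume (E). Then (K) holds by Lemma \ref{lem:K}.

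Let $u$ be normalized, and take $G$ and $B$ from Proposition \ref{prop:witness}. By (E), $B$ has an extension $S$ to $Z=u(\R^N)$ with values in $\ell_1(\ell_2)$ and $\|S\|\le3KM$. Using \eqref{eq:jensen}, \eqref{eq:hs} and Proposition \ref{prop:factor}, we get
\[
\tfrac16(\ell(u)-3K)\le\EE\|Su\Pi_Gg\|\le\EE\|Sug\|\le\gamma_2(S)\le1200KM^3.
\]
Hence $T_2(X)\le10^4KM^3$.
\end{proof}

\section{A particular choice of the space}

In this section we answer the second question.

\begin{thm}\label{thm:example}
There is a separable Banach space $X$ with the following properties.
\begin{enumerate}
\item Every operator $B$ from a subspace of $X$ into a Hilbert space has an extension to $X$ of norm at most $110\|B\|$.
\item $X$ has a subspace with a 1-unconditional basis that is not of type 2.
\item $X$ fails $(M_1)$.
\end{enumerate}
\end{thm}

Since the first property passes to subspaces, $(M_2)$ does not imply type 2 even for Banach lattices.

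\subsection{Construction and basic properties}
The construction is modelled on convexified Tsirelson spaces \cite[Chapter 13]{Pis89} and on the Schreier families \cite{AA}, with ranks of matrices in place of cardinalities of sets.

Let $\mathcal V$ be the space of finitely supported sequences $x=(x_n)_{n\ge2}$ with $x_n\in\R^{n\times n}$, and put $|x|^2=\sum_n\|x_n\|_{\HS}^2$. For $m\ge2$, let $P_m$ be the projection that keeps the blocks with $n\ge m$. Thus $P_2=I$. Define
\begin{align*}
\A_0&=\{x\in\mathcal V : \rank x_n\le1\text{ for all }n\},\\
\A_{j+1}&=\{P_m(x^1+\dots+x^m) : m\ge2,\ x^1,\dots,x^m\in\A_j\}.
\end{align*}
These sets increase with $j$. By induction on $j$, they are invariant under $x\mapsto(a_nx_n)_n$ for arbitrary matrices $a_n$. By induction on $r$,
\begin{equation}\label{eq:union}
P_mx\in\A_{j+r}\quad\text{if $x$ is a sum of at most $m^r$ elements of $\A_j$.}
\end{equation}

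Let $\mathcal H$ be the inner product space of finitely supported sequences $h=(h_j)_{j\ge0}$ in $\mathcal V$, with
\[
|h|_{\mathcal H}^2=\sum_j(j+1)^2|h_j|^2.
\]
Put $\sigma h=\sum_jh_j$, so that $|\sigma h|\le2|h|_{\mathcal H}$. We call $h$ an \emph{atom} if $h_j\in\A_j$ for all $j$. Scalar multiples of atoms are atoms. We define $X$ as the completion of $\mathcal V$ under
\[
\|x\|=\inf\Big\{\sum_i|h^i|_{\mathcal H} : x=\sum_i\sigma h^i\text{ with finitely many atoms }h^i\Big\}.
\]
This is a norm, since $|x|\le2\|x\|$. For $x\in\A_0$ we have $\|x\|\le|x|$. The map $x\mapsto(a_nx_n)_n$ is a contraction of $X$ if all $a_n$ have operator norm at most one. In particular, projections onto sets of blocks are contractions, and the diagonal matrix units form a 1-unconditional basic sequence.

If $P_mx=0$, then singular value decompositions of the blocks express $x$ as an orthogonal sum of at most $m$ elements of $\A_0$. Hence
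\begin{equation}\label{eq:head}
\|x\|\le\sqrt m\,|x|\quad\text{on }\ker P_m,\qquad\dim\ker P_m\le m^3.
\end{equation}
The remaining blocks are controlled by the next lemma, which uses Maurey's empirical method \cite{Pis81}.

\begin{lem}\label{lem:tail}
Let $h=\sum_ih^i$ be a finite sum of atoms with $\sum_i|h^i|_{\mathcal H}\le1$. Then, for all $m\ge2$,
\[
\|P_m\sigma h\|\le9|h|_{\mathcal H}+65m^{-4}.
\]
\end{lem}
\begin{proof}
Suppose first that $h'$ is a sum of at most $m^r$ atoms. By \eqref{eq:union}, placing $P_mh'_j$ at position $j+r$ for every $j$ yields an atom. As $j+r+1\le(r+1)(j+1)$,
\begin{equation}\label{eq:few}
\|P_m\sigma h'\|\le(r+1)|h'|_{\mathcal H}.
\end{equation}

Now consider the random atom that equals $h^i/|h^i|_{\mathcal H}$ with probability $|h^i|_{\mathcal H}$, and zero with the remaining probability. It has mean $h$ and norm at most one. Averaging $m^{2r}$ independent copies shows that there is a sum $h^{(r)}$ of at most $m^{2r}$ atoms with $|h-h^{(r)}|_{\mathcal H}\le m^{-r}$.

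The difference $h^{(r+1)}-h^{(r)}$ is a sum of at most $m^{2r+3}$ atoms and has norm at most $2m^{-r}$. Moreover, $h^{(r)}\to h$ in the finite-dimensional span of the $h^i$. Thus \eqref{eq:few} gives
\[
\|P_m\sigma h\|\le9|h^{(4)}|_{\mathcal H}+\sum_{r\ge4}2(2r+4)m^{-r}\le9|h|_{\mathcal H}+(9+56)m^{-4}.\qedhere
\]
\end{proof}

A lower bound for the norm follows from the usual repeated averaging. We write $\|\cdot\|_{S_1}$ for the nuclear norm.

\begin{lem}\label{lem:lower}
For all $\eta>0$ and $n_0\ge2$ there is a finitely supported probability vector $(\mu_n)_{n\ge n_0}$ such that
\begin{equation}\label{eq:lower}
\sum_n\sqrt{\mu_n/n}\,\|x_n\|_{S_1}\le\eta\|x\|\qquad(x\in\mathcal V).
\end{equation}
\end{lem}
\begin{proof}
Put $\rho_\mu(x)=\sum_n\mu_n\rank(x_n)/n$. This quantity is subadditive in $x$ and at most one. We claim that for all $j$, $\varepsilon>0$ and $n_0$ there is $\mu$, finitely supported in $[n_0,\infty)$, with $\rho_\mu\le\varepsilon$ on $\A_j$.

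For $j=0$ take a point mass at a large $n$. Assume the claim for $j$ and fix an integer $L\ge2/\varepsilon$. Choose successively $\mu^1,\dots,\mu^L$ and $n_0=b_0<b_1<\dots<b_L$ such that $\mu^t$ is supported in $(b_{t-1},b_t]$ and $\rho_{\mu^t}\le1/(Lb_{t-1})$ on $\A_j$. Let $x=P_m(x^1+\dots+x^m)$ with $x^i\in\A_j$. If $b_t<m$, then $\rho_{\mu^t}(x)=0$. If $b_{t-1}\ge m$, then $\rho_{\mu^t}(x)\le1/L$. At most one index $t$ falls under neither case. Hence the average $\mu$ of the $\mu^t$ satisfies $\rho_\mu(x)\le2/L$, and the claim follows.

Take $\mu$ from the claim for $j=J$ and $\varepsilon$. The left-hand side of \eqref{eq:lower} is a seminorm $q(x)$. Since $\|x_n\|_{S_1}^2\le\rank(x_n)\|x_n\|_{\HS}^2$, we have $q(x)\le\rho_\mu(x)^{1/2}|x|$. For an atom $h$ this gives
\[
q(\sigma h)\le\Big(\sum_j\frac{\rho_\mu(h_j)}{(j+1)^2}\Big)^{1/2}|h|_{\mathcal H}\le\Big(2\varepsilon+\frac1{J+1}\Big)^{1/2}|h|_{\mathcal H}.
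\]
Choosing $J$ large and $\varepsilon$ small completes the proof.
\end{proof}

\subsection{Hilbert space targets}
The extension property rests on the following estimate.

\begin{prop}\label{prop:basis}
Let $h^1,\dots,h^N$ be atoms with $\sum_i|h^i|_{\mathcal H}^2\le1$, and define $u\colon\R^N\to X$ by $ue_i=\sigma h^i$. Then every subspace $G\subset\R^N$ has an orthonormal basis $(f_l)$ with $\sum_l\|uf_l\|^2\le105^2$.
\end{prop}
\begin{proof}
Define $U\colon\R^N\to\mathcal H$ by $Ue_i=h^i$. Let $(f_l)$ be a basis of right singular vectors of $U|_G$, with singular values $s_1\ge s_2\ge\cdots$. We set $s_l=0$ for $l>\dim G$. Then $\sum s_l^2\le1$.

For $k\ge0$, consider the indices $16^k\le l<16^{k+1}$ and put $m=2^{k+1}$. By the Cauchy--Schwarz inequality, Lemma \ref{lem:tail} applies to $Uf_l=\sum_i\langle f_l,e_i\rangle h^i$. Hence
\[
\|P_muf_l\|\le9s_l+65/l.
\]
On the span of these $f_l$, the operator $(I-P_m)u$ has rank at most $m^3$, and its norm as a map into $(\mathcal V,|\cdot|)$ is at most $2s_{16^k}$. By \eqref{eq:head},
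\[
\sum_{16^k\le l<16^{k+1}}\|(I-P_m)uf_l\|^2\le m\cdot m^3\cdot4s_{16^k}^2=64\cdot16^ks_{16^k}^2 .
\]
Monotonicity gives $\sum_k16^ks_{16^k}^2\le16/15$. Altogether,
\[
\Big(\sum_l\|uf_l\|^2\Big)^{1/2}\le9+\frac{65\pi}{\sqrt6}+8\sqrt{16/15}\le105.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}, part 1]
Let $B\colon E\to H$ with $\|B\|\le1$. Suppose first that $E\subset X_m:=\ker P_m$. We may then assume that $H$ is finite-dimensional. Let $\mathcal B$ be the affine space of linear extensions $X_m\to H$ of $B$. Take atoms $h^1,\dots,h^N$ of norm one with all components in $X_m$, such that the $\sigma h^i$ span $X_m$.

Given a probability vector $p$, put $ue_i=\sqrt{p_i}\,\sigma h^i$ and $G=u^{-1}(E)$. Since $u(G^\perp)\cap E=\{0\}$, some $S\in\mathcal B$ vanishes on $u(G^\perp)$. With the basis of Proposition \ref{prop:basis},
\[
\sum_ip_i|S\sigma h^i|^2=\|Su\|_{\HS}^2=\sum_l|Buf_l|^2\le105^2.
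\]
The left-hand side is convex in $S$ and linear in $p$, and $p$ ranges over a compact convex set. By the minimax theorem, there is $S\in\mathcal B$ with $\max_i|S\sigma h^i|\le106$. The set of such $S$ is compact. By the finite intersection property, one $S$ works for all atoms of norm one with components in $X_m$. These atoms determine the norm of $X_m$, so $\|S\|\le106$.

Next let $E\subset X$ be finite-dimensional. The contractions $R_m=I-P_m$ converge strongly to the identity, so $\|R_mx\|\ge\frac{106}{110}\|x\|$ on $E$ for large $m$. Extend the operator $R_mx\mapsto Bx$ from $R_mE$ to $X_m$, and compose with $R_m$. This is an extension of $B$ of norm at most $110$.

For general $E$, extend the restrictions of $B$ to all finite-dimensional subspaces of $E$, and take a cluster point of this net in the weak operator topology.
\end{proof}

\subsection{Type 2 and the target $\ell_1$}

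\begin{proof}[Proof of Theorem \ref{thm:example}, parts 2 and 3]
Take $\mu$ from Lemma \ref{lem:lower}. Multiply each diagonal matrix unit of the $n$th block by $\sqrt{\mu_n/n}$. The squared norms of the resulting vectors add up to at most one. By \eqref{eq:lower}, their Gaussian sum has expected norm at least $\sqrt{2/\pi}/\eta$. As $\eta$ is arbitrary, the closed span of the diagonal matrix units is not of type 2. This proves part 2.

For part 3, consider the random vectors
\[
\xi=\Big(\frac{\sqrt{\mu_n}}n\,\Gamma_n\Big)_n,\qquad\zeta=\Big(\frac{\sqrt{\mu_n}}n\,a_nb_n^{\top}\Big)_n,
\]
where all entries of $\Gamma_n\in\R^{n\times n}$ and $a_n,b_n\in\R^n$ are independent standard Gaussians. The two vectors have the same covariance. Since $\zeta\in\A_0$, we have $\EE\|\zeta\|^2\le1$. Writing $\xi=ug$, it follows that
\[
\|u\|^2=\sup_{y\in B_{X^*}}\EE\,y(\zeta)^2\le1.
\]
From $\EE\|\Gamma_n\|_{\HS}^2=n^2$, $\EE\operatorname{tr}\big((\Gamma_n\Gamma_n^\top)^2\big)\le3n^3$ and H\"older's inequality we get $\EE\|\Gamma_n\|_{S_1}\ge n^{3/2}/\sqrt3$. Thus \eqref{eq:lower} yields $\ell(u)\ge1/(\sqrt3\eta)$.

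For $y\in X^*$ we can write $y(\zeta)=\langle Aa,b\rangle$ with a matrix $A$ and independent standard Gaussian vectors $a,b$. Then
\[
\EE|y(\zeta)|=\sqrt{2/\pi}\,\EE|Aa|\ge\frac2\pi\|A\|_{\HS}\ge\frac12\EE|y(\xi)|.
\]
Summing over coordinates, we see that every $S\colon X\to\ell_1$ satisfies
\begin{equation}\label{eq:l1}
\EE\|Sug\|\le2\,\EE\|S\zeta\|\le2\|S\|.
\end{equation}

By part 1 and Lemma \ref{lem:K}, $X$ satisfies (K). Take $B$ from Proposition \ref{prop:witness}. Its target embeds into $\ell_1$ by a map $J$ with $\|y\|\le\|Jy\|\le2\|y\|$. Then $\|JB\|\le6K$, while by \eqref{eq:jensen} and \eqref{eq:l1} every extension $S\colon X\to\ell_1$ of $JB$ satisfies
\[
12\|S\|\ge\frac1{\sqrt3\eta}-3K.
\]
Since $\eta$ and $n_0$ are arbitrary, we find subspaces $E_t$, $t\ge1$, supported on disjoint sets of blocks, and contractions $B_t\colon E_t\to\ell_1$ with no extension of norm at most $4^t$. The map $\sum_tx^t\mapsto(2^{-t}B_tx^t)_t$, where $x^t\in E_t$, is a contraction into $\ell_1(\ell_1)=\ell_1$. It has no bounded extension.
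\end{proof}

\section{Linear reconstruction from noisy data}

We turn to the third question. An unknown $x\in B_X$ is observed through $N$ scalar channels
\[
y_i=T_ix+\delta_ig_i,\qquad T_i\in X^*,\quad\delta_i\ge0,
\]
and the aim is to estimate $Bx$ for a given $B\colon X\to\R^d$. The minimax risk is
\[
r^2=\inf_\varphi\sup_{x\in B_X}\EE|\varphi(y)-Bx|^2,
\]
where $\varphi$ ranges over Borel maps. With $T=(T_i)_i$ and $\Delta=\operatorname{diag}(\delta_i)$, the infimum over linear maps is
\begin{equation}\label{eq:rlin}
r_{\lin}^2=\inf_L\big(\|LT-B\|^2+\|L\Delta\|_{\HS}^2\big).
\end{equation}

\begin{thm}\label{thm:stat}
If $X$ has type 2, then $r_{\lin}\le70\,T_2(X)\,r$ for all $T$, $\Delta$ and $B$. Conversely, if there is $M$ such that $r_{\lin}\le Mr$ for all $T$, $\Delta$ and $B$, then $X$ has type 2.
\end{thm}

The first part follows the Gaussian prior argument of Juditsky and Nemirovski \cite{JN1,JN2}. The converse uses \eqref{eq:tik} with the choice $\lambda_i=\delta_i^{-1}$ for squared discrepancies from \cite[Section 3.1]{HHK}, instead of the likelihood weights $\delta_i^{-2}$.

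\begin{proof}
\emph{Sufficiency.} We pass to the quotient of $X$ by $\ker T\cap\ker B$. It is finite-dimensional, and its type 2 constant is at most $T_2(X)$. This step is harmless because the lower bound for $r$ will only use the open unit ball.

Write $\|LT-B\|^2$ as the maximum of $\operatorname{tr}((LT-B)Q(LT-B)^\top)$ over $Q$ in the compact convex hull of $\{x\otimes x : \|x\|\le1\}$. By the minimax theorem, there is a normalized $u$ such that
\[
r_{\lin}^2=\inf_L\EE|Ly-B\xi|^2,\qquad\text{where }\xi=ug',\quad y=T\xi+\Delta g,
\]
and $g'$ is independent of $g$. Hence $r_{\lin}^2=\EE|\zeta|^2$, where $\zeta=B\xi-\EE[B\xi\,|\,y]$ is centered Gaussian and independent of $y$.

Put $t=7T_2(X)$ and $y'=y/t+\sqrt{1-t^{-2}}\,\Delta g''$, with an independent $g''$. Given $\xi$, the vector $y'$ is distributed as an observation of the signal $\xi/t$. For any estimator $\varphi$,
\[
B\xi/t-\varphi(y')=(\zeta+v)/t
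\]
with $v$ independent of $\zeta$. Now $\max(|\zeta+v|,|-\zeta+v|)\ge|\zeta|$ and $\EE|\zeta|^4\le3r_{\lin}^4$. Symmetry and the Paley--Zygmund inequality give
\[
\PP\big(|\zeta+v|^2\ge r_{\lin}^2/2\big)\ge\tfrac12\,\PP\big(|\zeta|^2\ge r_{\lin}^2/2\big)\ge\tfrac1{24}.
\]
On the other hand, $\PP(\|\xi\|\ge t)\le1/49$. Consequently
\[
r^2\ge\Big(\frac1{24}-\frac1{49}\Big)\frac{r_{\lin}^2}{2t^2}\ge\frac{r_{\lin}^2}{70^2\,T_2(X)^2}.
\]

\emph{Necessity.} We first use exact data to verify (K). Let $B_0\colon E\to\R^d$ be a contraction on a finite-dimensional subspace, and take $X'$ from \eqref{eq:mazur} with $Z=E$. Let $B\colon X\to\R^d$ be any operator that equals $B_0$ on $E$ and zero on $X'$. Its restriction to $E\oplus X'$ has norm at most 2. Let $T$ be surjective with kernel $E\oplus X'$, and let $\Delta=0$.

Using a linear right inverse of $T$ and a fine finite net of $T(B_X)$, we obtain a Borel map $\psi$ with $T\psi(y)=y$ and $\|\psi(y)\|\le2$ on $T(B_X)$. The estimator $B\psi$ shows that $r\le6$. Hence $\|B-LT\|\le6M+1$ for some $L$. Since $B-LT$ extends $B_0$, Lemma \ref{lem:K} yields (K).

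Now let $u\ne0$ be normalized, apply Lemma \ref{lem:svd}, and keep only the indices with $s_i>0$. Choose
\[
T_i=w_i,\qquad\delta_i=s_i,\qquad Bx=\big(w_i(x)/\sqrt{s_i}\big)_i.
\]
By \eqref{eq:hs}, the expression minimized in \eqref{eq:rlin} is at least
\[
\sum_i\big(|s_iLe_i-\sqrt{s_i}e_i|^2+|s_iLe_i|^2\big)\ge\frac12\sum_is_i .
\]
Thus $r_{\lin}^2\ge\ell(u)/2$.

Let $\hat y$ minimize $\sum_i\lambda_i(z_i-y_i)^2$, with $\lambda_i=\delta_i^{-1}$, over $z$ in the closure of $T(B_X)$. The estimator $(\hat y_i/\sqrt{s_i})_i$ has squared error
\[
\sum_i\lambda_i(\hat y_i-T_ix)^2\le\sum_i\lambda_i(\hat y_i-T_ix)(y_i-T_ix)=\langle\hat y-Tx,g\rangle\le2\Big\|\sum_ig_iw_i\Big\|,
\]
where the first inequality is the optimality condition for $\hat y$. Hence $r^2\le2K$, and $\ell(u)\le4KM^2$.
\end{proof}

We finally specialize to direct observations. For a symmetric convex body $C\subset\R^n$, the Kolmogorov width $d_m(C)$ is the infimum of $\sup_{x\in C}|x-\Pi x|$ over orthogonal projections $\Pi$ of rank $m$.

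\begin{cor}\label{cor:ney}
Let $X$ be $\R^n$ with unit ball $C$, and let $r^2$ be the minimax risk for estimating $x\in C$ from $y=x+\delta g$. Then
\[
\min_{0\le m\le n}\big(\delta^2m+d_m(C)^2\big)\le2\cdot10^4\,T_2(X)^2\,r^2.
\]
\end{cor}
\begin{proof}
Given a matrix $L$, let $\Pi$ project onto the span of the right singular vectors of $I-L$ with singular value below $1/2$. Then $|x-\Pi x|\le2|x-Lx|$ for all $x$. Moreover, $|Lv|\ge|v|/2$ on the range of $\Pi$, so $\rank\Pi\le4\|L\|_{\HS}^2$. The left-hand side is therefore at most $4r_{\lin}^2$, and Theorem \ref{thm:stat} applies.
\end{proof}

\begin{rem}
Neykov's conjecture is stated with the local entropy rate in place of $r^2$. The two agree up to absolute constants \cite{Ney1}, so the corollary proves it with a quadratic polynomial.

Let $C=\{x : \|Ax\|_p\le1\}$, where $2\le p\le\infty$ and $A$ is injective with $k$ rows. Then $T_2(X)^2$ is at most a constant times $\min\{p,\log(1+k)\}$. Projection estimators are thus minimax up to this factor. This proves Conjecture 7.1 of Javanmard and Zhang \cite{JZ} in the form quoted in \cite{Ney2}, and for fixed $p<\infty$ no logarithm is needed.
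\end{rem}

\end{document}
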